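\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}
\def\les{\lesssim}
\def\pa{\partial}
\def\HH{\mathcal{H}}
\def\MM{\mathcal{M}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\NN{\mathcal{N}}
\def\DD{\mathcal{D}}
\def\pp{\mathfrak{p}}
\def\dd{\mathbf{d}}
\def\dm{\frac{d\mu}{\mu}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{On Schr\"odinger Maps with Large Critical Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger maps equation in $n+1$ dimensions, $n\ge 2$, with values in a compact K\"ahler manifold, is locally well-posed in $H^s$ for every $s\ge \frac n2$ and for data of any size. In two dimensions this covers all data of finite energy. The dependence on the data is Lipschitz if $s>\frac n2$. If $s=\frac n2$ it is continuous, and in general not uniformly so.
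\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact K\"ahler manifold, isometrically embedded in $\R^{n'}$. For $y\in N$ let $\pi(y)$ be the orthogonal projection onto $T_yN$, and let $J(y)$ be the complex structure, extended by zero to the normal space. The critical points of the energy
\[
E(u)=\frac12\int_{\R^n}|\nabla u|^2dx,\qquad u:\R^n\to N,
\]
are the harmonic maps, $\pi(u)\Delta u=0$. The Hamiltonian flow of $E$ is the Schr\"odinger maps equation
\begin{equation}\label{SM}
\pa_tu=J(u)\Delta u,\qquad u(0)=u_0 .
\end{equation}
For $N=\Sp^2$ it reads $\pa_tu=u\times\Delta u$. The scaling $u(\la^2t,\la x)$ preserves the equation and the $\dot H^{n/2}$ norm. Thus $s\ge\frac n2$ is the natural range for a local theory in $H^s$. We assume $n\ge2$ throughout.

For small data this range has been covered. Bejenaru \cite{Be1} proved local well-posedness for small data in $H^s$, $s>\frac n2$, by working with a derivative Schr\"odinger equation in stereographic coordinates. Ionescu and Kenig \cite{IK1} independently treated $s>\frac{n+1}2$. Global results in the critical Besov space are in \cite{Be2,IK2}, see also \cite{Be3}. The critical Sobolev space was reached by Bejenaru, Ionescu and Kenig \cite{BIK} for $n\ge4$, and by the same authors with Tataru \cite{BIKT} for $n\geq2$. Li \cite{Li1,Li2} extended this to compact K\"ahler targets.

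As pointed out in \cite{Be1}, large data cannot be reduced to small data by rescaling, and for them much less is known. The classical theory of Ding and Wang \cite{DW} and McGahagan \cite{Mc} needs $s>\frac n2+1$. For $n=2$ and $N=\Sp^2$, the gauged system has solutions at a regularity corresponding to $s>\frac32$, see \cite{Ka,KN}, and they are unique for $s>\frac74$, see \cite{KK}. Uniqueness for the map itself at $s=2$ is in \cite{Sh}. On tori, Tu and Zhou \cite{TZ} recently reached $s>\frac n2+\frac56$, and $s>\frac n2+\frac12$ if $N=\Sp^2$ and $n\ge3$. At the critical level and without symmetry, the large data results known to us concern regular solutions in two dimensions below the harmonic map threshold. They are the work of Smith \cite{Sm1,Sm2} on data with dispersed energy, and the continuation criteria in $L^4$ type norms of Dodson and Smith \cite{DS} and of Chung and Han \cite{CH}.

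In this paper we remove the smallness assumption in the whole range $s\ge\frac n2$, including the endpoint. The space of data is
\[
\HH^s=\{u:\R^n\to N:\ \nabla u\in H^{s-1}\},
\]
with the distance $\|\nabla(u-v)\|_{H^{s-1}}+\|u-v\|_{L^2(|x|<1)}$. It contains the maps which differ from a constant by an $H^s$ function. For $n=2$, $\HH^1$ consists of all maps of finite energy. For rough maps a product $G\Delta u$ always means $\pa_j(G\pa_ju)-\pa_jG\,\pa_ju$. A \emph{strong solution} on an interval $I$ is a distributional solution of \eqref{SM} such that
\[
u\in C(I;\HH^{n/2}),\qquad |\nabla|^{n/2}u\in L^{\frac{2(n+2)}n}(I'\times\R^n)\quad\text{for all compact }I'\subset I .
\]
For $n=2$ the second condition is $\nabla u\in L^4_{t,x}$.

We now describe the method. After a change of gauge, $\nabla u$ becomes a function $\psi$ which solves a magnetic Schr\"odinger equation. Its potential $A$ is roughly $\sum_\la u_\la\nabla u_{\le\la}$. The gauge is obtained by parallel transport along the \emph{linear} mollification of $u$. It is a continuous version of the gauges used for wave maps by Tao \cite{Tao1} and Tataru \cite{Ta}. Unlike the caloric gauge of \cite{Tao2,BIKT}, it exists at any energy and in any homotopy class. The proof then rests on two estimates.

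\begin{itemize}
\item (\emph{linear estimate}) If $|A|$ is a local smoothing weight, even with a large constant, and if certain space-time norms of $A$ are small, then the magnetic equation satisfies Strichartz estimates.
\item (\emph{bilinear estimate}) Solutions of magnetic equations satisfy the bilinear $L^2$ estimate of free waves. Since $A$ is quadratic, this shows that $|A|$ is a local smoothing weight.
\end{itemize}

The only small quantity in the argument is $\|\nabla u\|_{L^{n+2}_{t,x}}$, and it is small on short time intervals. The passage from smoothing to Strichartz estimates follows Rodnianski and Schlag \cite{RS}. The bilinear estimate comes from an interaction Morawetz identity \cite{CKSTT}, an idea due to Planchon and Vega \cite{PV}. This idea was applied to Schr\"odinger maps in \cite{Sm1,DS}, and related arguments are in \cite{IT,TZ}.

\begin{theorem}\label{T1}
Let $n\ge2$, $s\ge\frac n2$ and $u_0\in\HH^s$.

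a) The problem \eqref{SM} has a unique maximal strong solution $u$, defined on an open interval $(T_-,T_+)\ni0$. It belongs to $C((T_-,T_+);\HH^s)$ and its energy is constant.

b) For every $M>0$ there is $c=c(M,n,N)>0$ such that if, for some $\La>0$,
\begin{equation}\label{tail}
\|u_0\|_{\dot H^{n/2}}\le M,\qquad \|P_{>\La}u_0\|_{\dot H^{n/2}}\le c,
\end{equation}
then $|T_\pm|>c\La^{-2}$. Here $P_{>\La}$ is the smooth projection to frequencies $|\xi|>\La$.

c) Let $I\subset(T_-,T_+)$ be compact and $u_0^j\to u_0$ in $\HH^s$. For large $j$ the solution with data $u_0^j$ exists on $I$, and it converges to $u$ in $C(I;\HH^s)$.

d) Let $s>\frac n2$ and $M>0$. There are $T,C>0$ such that any two solutions whose data satisfy $\|\nabla u_0\|_{H^{s-1}},\|\nabla\tilde u_0\|_{H^{s-1}}\le M$ exist on $[-T,T]$, and
\[
\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_{H^s}\le C\|u_0-\tilde u_0\|_{H^s}.
\]
\end{theorem}

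Letting $\La\to0$ in b) recovers the known global existence for small critical data. Large solutions may blow up \cite{MRR,Pe}, and then by scaling the life-span cannot depend on $M$ alone. Blow-up is governed by the following criterion, in which there is no energy threshold.

\begin{theorem}\label{T2}
If $T_+<\infty$, then $\|\nabla u\|_{L^{n+2}([0,T_+)\times\R^n)}=\infty$ or $\lim_{t\to T_+}\|u(t)\|_{\dot H^{n/2}}=\infty$. In particular, for $n=2$ a finite energy solution continues as long as $\|\nabla u\|_{L^4_{t,x}}$ is finite.
\end{theorem}

Part d) of Theorem \ref{T1} does not extend to the endpoint. The analogous fact for wave maps is due to D'Ancona and Georgiev \cite{DG}.

\begin{proposition}\label{P0}
Let $N=\Sp^2$ and $e_1=(1,0,0)$. For all small $r>0$ and all $T>0$, the map $u_0-e_1\mapsto u-e_1$, defined for data with $\|u_0-e_1\|_{H^{n/2}}\le r$, is not uniformly continuous from $H^{n/2}$ to $C([0,T];H^{n/2})$.
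\end{proposition}

We mention two limitations. Uniqueness is proved among strong solutions, not in all of $C(I;\HH^s)$. Also, we use the K\"ahler structure, so we do not treat the general analytic coefficient $Q(u,\bar u)$ which is allowed in the model equation of \cite{Be1}.

Section \ref{not} fixes the notation. Sections \ref{lin} and \ref{bil} contain the linear and the bilinear estimates, and Section \ref{alg} the product estimates. In Section \ref{non} we construct the gauge and bound smooth solutions. Section \ref{dif} deals with differences of solutions. The results above are proved in Section \ref{main}.

\section{Notations and Definitions}\label{not}

We fix an integer $k\ge n$, which bounds the regularity under consideration. Unless stated otherwise, the constants in $\les$ depend only on $n$, $N$ and $k$. Repeated spatial indices are summed and $\pa_0=\pa_t$. In Sections \ref{not}--\ref{dif}, $I$ is a compact interval containing $0$, and $\|\cdot\|_r$ is the norm of $L^r(I\times\R^n)$. We set
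\[
p=\frac{2(n+2)}n,\quad q=n+2,\quad \sigma=\frac n2-1,\qquad\text{so that}\quad \frac1p+\frac1q=\frac12,\quad\frac1{p'}=\frac1p+\frac2q .
\]
The Strichartz space is $S=L^\infty_tL^2_x\cap L^p_{t,x}$. Translates are written $f^h(t,x)=f(t,x+h)$.

Let $0\le\varphi\le1$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $\mu>0$, $P_{\le\mu}$ is the spatial multiplier with symbol $\varphi(\xi/\mu)$, and
\[
P_{>\mu}=1-P_{\le\mu},\quad \dot P_\mu=\mu\pa_\mu P_{\le\mu},\quad P_\mu=P_{\le\mu}-P_{\le\mu/2},\quad \tilde P_\mu=P_{\le4\mu}-P_{\le\mu/8}.
\]
We write $f_\la=P_\la f$. Sums over frequencies run over $2^\Z$. The kernel of a smooth multiplier at scale $\la$ is dominated by $K_\la(x)=\la^n(1+\la|x|)^{-n-1}$.

A \emph{weight} is a function $\om:2^\Z\to(0,\infty)$ with $\om(\la)\le\om(2\la)\le2^k\om(\la)$. An example is
\[
\om_\La(\la)=\la^\sigma\min(1,\la/\La).
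\]
For a sequence $x_\la$ and a norm $Y$ we define
\[
\|x_\la\|_{\ell^2_\om}^2=\sum_\la\om(\la)^2x_\la^2,\qquad \|f\|_{Y,\om}=\big\|\,\|f_\la\|_Y\big\|_{\ell^2_\om}.
\]
In the subscripts we write $r$ for $L^r(I\times\R^n)$, and $a$ for $\om=\la^a$. For a function of $x$ alone, $\|f\|_\om$ is this norm with $Y=L^2_x$. Littlewood--Paley theory gives
\begin{equation}\label{LP}
\|f\|_{r,0}\les\|f\|_r\quad(1<r\le2),\qquad \|f\|_r\les\|f\|_{r,0}\quad(2\le r<\infty).
\end{equation}
By interpolation and Bernstein's inequality,
\begin{equation}\label{Bern}
\|P_{\le\la}f\|_q\les\la^\sigma\|f\|_S,\qquad \|f\|_q+\|f\|_{q,0}+\|f\|_{L^\infty L^n}\les\|f\|_{S,\sigma}.
\end{equation}

Given $\phi\in L^\infty L^2$ we introduce the seminorm
\[
\|f\|_{Y_\phi}=\sup_h\big\||f|\,|\phi^h|\big\|_2 .
\]
From now on $Y$ and $Y'$ stand for any of $L^r$ with $r\ge2$, $L^\infty L^2$, $L^\infty L^n$, $S$, $Y_\phi$. These are translation invariant and monotone in $|f|$, and by Minkowski's inequality
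\begin{equation}\label{conv}
\|(K_\la*|f|^2)^{1/2}\|_Y\les\|f\|_Y .
\end{equation}

A \emph{weak solution} is a distributional solution $v:I\times\R^n\to N$ with $\nabla v\in L^\infty L^2$. By the equation and Bernstein's inequality, $\pa_tP_{\le\la}v\in L^\infty L^2$. Also $\|P_{>\la}v\|_{L^\infty L^2}=O(\la^{-1})$. Hence
\begin{equation}\label{CL2}
v-v(0)\in C(I;L^2),
\end{equation}
with a bound depending only on $|I|$ and $\|\nabla v\|_{L^\infty L^2}$. A \emph{smooth solution} is one with $\nabla u\in L^\infty H^l$ for all $l$. All its space-time derivatives of positive order are bounded and lie in $L^\infty L^2$, and its energy is constant. For a smooth solution the norms $\|\nabla u\|_{S,\om}$ and $\|\nabla u\|_{Y_\phi,-1/2}$ are finite. At low frequencies this follows from Bernstein's inequality and from $\|\nabla u_\la(t)-\nabla u_\la(0)\|_{L^2}=O(\la)$.

\section{Linear estimates}\label{lin}

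Fix $0<\e\le1$ and an integer $m$. A \emph{potential} is an $n$-tuple $A$ of smooth functions on $I\times\R^n$, with values in the skew-Hermitian $m\times m$ matrices, which are bounded together with all their derivatives and satisfy
\[
\|A\|_q+\|\nabla A\|_{q/2}\le\e^3 .
\]
We set $L_A\phi=i\pa_t\phi+\Delta\phi+2\pa_j(A_j\phi)$. A \emph{wave of frequency $\nu$} is a $\C^m$-valued function with $\phi,\pa_t\phi\in L^\infty L^2$ and Fourier support in $\nu/8\le|\xi|\le8\nu$. For $r=1,2$ a wave satisfies
\begin{equation}\label{pt}
|\phi|^r+\nu^{-r}|\nabla\phi|^r\les K_\nu*|\phi|^r,\qquad \nu^2|\phi|^2\les K_\nu*|\nabla\phi|^2 .
\end{equation}
We measure waves by
\[
\MM_A(\phi)^2=\|\phi(0)\|_{L^2}^2+\e^2\|\phi\|_p^2+\sup_h\iint|L_A\phi|\,|\phi^h|\,dxdt .
\]
The \emph{smoothing constant} $\kappa(a)$ of a bounded function $a\ge0$ is the best constant in
\[
\nu\iint a|\phi|^2dxdt\le\kappa(a)\,\MM_{A'}(\phi)^2,
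\]
over all $\nu$, all waves $\phi$ of frequency $\nu$ and all potentials $A'$. We may translate $\phi$ and $A'$ together. In view of \eqref{pt} this gives
\begin{equation}\label{kap}
\sup_h\|a^{1/2}\phi^h\|_2+\nu^{-1}\|a^{1/2}\nabla\phi\|_2\les(\kappa(a)/\nu)^{1/2}\MM_{A'}(\phi).
\end{equation}

In the main result of this section the number $\kappa_0$ need not be small.

\begin{proposition}\label{Plin}
For every $\kappa_0$ there are $\e_0,C>0$ with the following property. Let $\e\le\e_0$ and let $A$ be a potential with $\kappa(|A|)\le\kappa_0$. Let $\phi=\tilde P_\nu\phi$ be a wave with $L_A\phi=f+f'$ and $|f'|\le a^{1/2}F$. Then
\begin{equation}\label{elin}
\|\phi\|_S+\MM_A(\phi)\le C\Big(\|\phi(0)\|_{L^2}+\|f\|_{p'}+(\kappa(a)/\nu)^{1/2}\|F\|_2\Big).
\end{equation}
\end{proposition}

We first record the balance laws for mass and momentum. Let
\[
\rho=|\phi|^2,\qquad \pp_j=\im\langle\pa_j\phi,\phi\rangle,\qquad T_{jl}=2\re\langle\pa_j\phi,\pa_l\phi\rangle-\tfrac12\pa_j\pa_l\rho,
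\]
where the Hermitian product is linear in its first argument.

\begin{lemma}\label{Lbal}
Let $A$ be a potential, $\phi$ a wave of frequency $\nu$, and $e=|L_A\phi|+|\nabla A||\phi|$. Then
\begin{align}
\pa_t\rho+2\pa_j\pp_j&=\pa_lO(|A||\phi|^2)+O(e|\phi|),\label{mass}\\
\pa_t\pp_j+\pa_lT_{jl}&=\pa_lO(|A||\phi||\nabla\phi|+e|\phi|)+O(e|\nabla\phi|),\label{mom}
\end{align}
and
\begin{equation}\label{en}
\|\phi\|_{L^\infty L^2}^2+\|e\phi\|_1+\nu^{-1}\|e\nabla\phi\|_1\les\MM_A(\phi)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\pa_t\phi=i\Delta\phi+2H_l\pa_l\phi+r$, where $H_l=iA_l$ is Hermitian and $|r|\les e$. The term $i\Delta\phi$ produces the fluxes on the left of \eqref{mass} and \eqref{mom}. The second term contributes $2\pa_l\langle H_l\phi,\phi\rangle$ to $\pa_t\rho$ and $2\pa_l\im\langle H_l\pa_j\phi,\phi\rangle$ to $\pa_t\pp_j$, up to terms in which a derivative falls on $H$. The third term contributes $2\re\langle r,\phi\rangle$ and $\pa_j\im\langle r,\phi\rangle+2\im\langle\pa_j\phi,r\rangle$. The last two bounds in \eqref{en} follow from \eqref{pt} and H\"older's inequality. The first follows by integrating \eqref{mass}.
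\end{proof}

\begin{proof}[Proof of Proposition \ref{Plin}]
Let $X$ be the bracket in \eqref{elin}, and write $\MM=\MM_A(\phi)$. We use the Strichartz estimate $\|v\|_S\les\|v(0)\|_{L^2}+\|(i\pa_t+\Delta)v\|_{p'}$. It shows that $\MM_0(e^{it\Delta}\tilde P_\nu v_0)\les\|v_0\|_{L^2}$. Therefore
\[
\|a^{1/2}e^{it\Delta}\tilde P_\nu v_0\|_2\les(\kappa(a)/\nu)^{1/2}\|v_0\|_{L^2}.
\]
We compose the dual of this bound with the Strichartz estimate. By the Christ--Kiselev lemma \cite{CK}, an integral operator bounded from $L^2_t$ to $L^p_t$, $p>2$, stays bounded when its kernel is restricted to $t'<t$. Thus, for vector valued $F'$,
\[
\Big\|\int_0^te^{i(t-t')\Delta}\tilde P_\nu(a^{1/2}F')(t')\,dt'\Big\|_p\les(\kappa(a)/\nu)^{1/2}\|F'\|_2 .
\]
Now write
\[
(i\pa_t+\Delta)\phi=\tilde P_\nu\big(f-2(\pa_jA_j)\phi+f'-2A_j\pa_j\phi\big).
\]
We place the first two terms in $L^{p'}$. We apply the last estimate to the third term and, with $a=|A|$ and \eqref{kap}, to the fourth. The result is $\|\phi\|_p\les X+(1+\kappa_0)\MM$. On the other hand, the definition of $\MM$ and \eqref{kap} give
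\[
\MM^2\les X^2+\e^2\|\phi\|_p^2+X\|\phi\|_p+X\MM .
\]
If $\e(1+\kappa_0)$ is small, these two inequalities and \eqref{en} imply \eqref{elin}.
\end{proof}

Frequency localization produces a commutator:
\begin{equation}\label{loc}
L_A\phi_\nu=P_\nu L_A\phi+2\CC_\nu(A,\phi),\qquad \CC_\nu(A,\phi)=\pa_j[A_j,P_\nu]\phi .
\end{equation}

\begin{lemma}\label{Lcom}
For any matrix valued $A$ we have
\[
\|\CC_\nu(A,\phi)\|_{p'}\les\|\nabla A\|_{q/2}\sum_{\la\ge\nu/8}\frac\nu\la\|\phi_\la\|_p+\min\Big(\|\tilde P_\nu\nabla A\|_{q/2}\|\phi\|_p,\ \|\tilde P_\nu\nabla A\|_2\|\phi\|_q\Big).
\]
\end{lemma}

\begin{proof}
The contribution of $P_{\le\nu/16}\phi$ is $-\pa_jP_\nu(\tilde P_\nu A_j\,P_{\le\nu/16}\phi)$, which gives the last term. For $\la\ge16\nu$ the contribution of $\phi_\la$ is $-\pa_jP_\nu(\tilde P_\la A_j\,\phi_\la)$, and we use H\"older's inequality. For the remaining $\la$ it is $[\pa_jA_j,P_\nu]\phi_\la+[A_j,P_\nu]\pa_j\phi_\la$. Here we use $\|[A,P_\nu]f\|_{p'}\les\nu^{-1}\|\nabla A\|_{q/2}\|f\|_p$, which follows from $\|A^h-A\|_{q/2}\le|h|\|\nabla A\|_{q/2}$.
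\end{proof}

\section{Bilinear estimates}\label{bil}

The next estimate makes no assumption on the smoothing constants of the potentials. This is what will allow us to bound those constants.

\begin{proposition}\label{Pbil}
Let $A,A'$ be potentials and let $\phi,\chi$ be waves of frequencies $\nu,\mu$. Then
\begin{equation}\label{b1}
\nu\big\||\phi||\chi|\big\|_2^2\les\mu^{n-1}\MM_{A'}(\phi)^2\MM_A(\chi)^2+\min(\nu,\mu^2/\nu)\|\phi\|_p^2\|\chi\|_q^2 .
\end{equation}
Consequently, if $f,\pa_tf\in L^\infty L^2$, then
\begin{equation}\label{b2}
\nu^{1/2}\|f\|_{Y_\phi,-1/2}\les\Big(\|\MM_A(f_\mu)\|_{\ell^2_\sigma}+\e^{-1}\|f\|_q\Big)\MM_{A'}(\phi).
\end{equation}
\end{proposition}

\begin{proof}
For $\nu\le\mu$, \eqref{b1} is H\"older's inequality. Let $\nu>\mu$ and normalize $\MM_{A'}(\phi)=\MM_A(\chi)=1$. The function $\Phi(x)=(\mu^{-2}+|x|^2)^{1/2}$ is convex and satisfies
\[
|\nabla\Phi|\le1,\qquad|\nabla^2\Phi|\les\min(\mu,|x|^{-1}),\qquad\nabla^2\Phi\gtrsim\mu\,\mathrm{Id}\quad\text{for }|x|\le\mu^{-1}.
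\]
We denote its derivatives by subscripts and define
\[
\mathcal I(t)=\iint\Phi_j(x-y)\big(\pp_j^\phi(x)\rho^\chi(y)-\rho^\phi(x)\pp^\chi_j(y)\big)dxdy .
\]
By \eqref{en}, $|\mathcal I|\les\nu$. We differentiate $\mathcal I$ using \eqref{mass} and \eqref{mom}, and integrate by parts. The fluxes on the left sides give
\[
\iint\Phi_{jl}(x-y)\big(T^\phi_{jl}\rho^\chi+\rho^\phi T^\chi_{jl}-4\pp^\phi_j\pp^\chi_l\big)dxdy=2\iint\Phi_{jl}(x-y)\re\langle Z_j,Z_l\rangle\,dxdy,
\]
where
\[
Z_j=\pa_j\phi(x)\otimes\overline{\chi(y)}+\phi(x)\otimes\overline{\pa_j\chi(y)} .
\]
Indeed, after moving one derivative between $x$ and $y$, the terms with $\pa_j\pa_l\rho$ add up to $\Phi_{jl}\pa_j\rho^\phi\pa_l\rho^\chi$, while the cross terms on the right equal $\Phi_{jl}(\pa_j\rho^\phi\pa_l\rho^\chi-4\pp_j^\phi\pp_l^\chi)$.

We claim that the right sides of \eqref{mass} and \eqref{mom} contribute $O(\nu)$ after integration in time. For the terms not in divergence form this follows from $|\nabla\Phi|\le1$ and \eqref{en}. For $\pa_lO(e|\phi|)$ and its analogue for $\chi$ it follows from $|\nabla^2\Phi|\les\mu$ and \eqref{en}. The remaining terms are bounded by
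\[
\int_I\iint|x-y|^{-1}\big(|A'||\phi||\nabla^l\phi|\big)(x)\big(|\chi||\nabla^{1-l}\chi|\big)(y)\,dxdydt,\qquad l=0,1,
\]
and by the same expressions with $(A',\phi)$ and $(A,\chi)$ interchanged. The first bracket has $L^{q'}$ norm $\les\e^3\e^{-2}\nu^l$. Let $\frac1r=\frac1q+\frac{n-1}n<1$. The Hardy--Littlewood--Sobolev inequality and interpolation give
\[
\big\||x|^{-1}*(|\chi||\nabla^{1-l}\chi|)\big\|_q\les\mu^{1-l}\|\chi\|^2_{L^{2q}L^{2r}}\le\mu^{1-l}\|\chi\|_p^{2/n}\|\chi\|_{L^\infty L^2}^{2-2/n}\les\mu^{1-l}\e^{-1}.
\]
The product is $O(\nu)$. The interchanged terms are estimated in the same way, and the claim follows.

Hence the integral of $|Z|^2$ over $t\in I$, $|x-y|\le\mu^{-1}$ is $O(\nu/\mu)$. Let $\Theta(h)=\||\nabla\phi||\chi^h|\|_2^2$. Since $|\nabla\phi(x)||\chi(y)|\le|Z|+|\phi(x)||\nabla\chi(y)|$, we obtain
\[
\mu^n\int_{|h|\le1/\mu}\Theta(h)\,dh\les\nu\mu^{n-1}+\mu^2\|\phi\|_p^2\|\chi\|_q^2 .
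\]
Translating $\chi$ and $A$, we get the same bound on every ball of radius $\mu^{-1}$. By \eqref{pt} we have $\Theta\les K_\mu*\Theta$, so the bound holds for $\sup\Theta$. Again by \eqref{pt}, $\nu^2\||\phi||\chi|\|_2^2\les\sup\Theta$. This proves \eqref{b1}.

For \eqref{b2}, apply \eqref{b1} to $\phi^h$ and $\chi=f_\mu$, take the supremum in $h$, divide by $\mu$ and sum. The last term is summable because $\sum_\mu\min(\nu/\mu,\mu/\nu)\les1$.
\end{proof}

\section{Algebra Properties}\label{alg}

This section does not involve the equation. The functions $G$ and $v$ below are bounded, and $f,\nabla v\in L^\infty L^2$. We say that $G(\mu)$, $\mu>0$, is a \emph{family of size $b$} if
\[
\|\nabla^jG(\mu)\|_\infty\le b\mu^j,\qquad0\le j\le k+2 .
\]
For a family of bilinear maps we define
\[
\BB_G(v,f)=\int_0^\infty G(\mu)(\dot P_\mu v,P_{\le\mu}f)\,\dm .
\]
In our applications this integral converges absolutely and uniformly. We prove two results.

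\begin{proposition}\label{Pprod}
a) Let $[G]=\|G\|_\infty+\sup_\la\|\nabla G_\la\|_{L^\infty L^n}$. If $\om$ is a weight or $\om=\la^{-1/2}$, and if $\eta\le\frac1{16}$ is dyadic, then
\begin{equation}\label{prod}
\|Gf\|_{Y,\om}\le C_\eta[G]\,\|f\|_{Y,\om}+C\eta\|f\|_{L^\infty L^n}\|\nabla G\|_{Y,\om}.
\end{equation}

b) For every weight $\om$,
\begin{align}
\|f_1f_2\|_{2,\om}&\les\|f_1\|_{p,\om}\|f_2\|_q+\|f_1\|_q\|f_2\|_{p,\om},\label{lei1}\\
\|f_1f_2\|_{p',\om}&\les\|f_1\|_{2,\om}\|f_2\|_q+\|f_1\|_{q/2}\|f_2\|_{p,\om}.\label{lei2}
\end{align}
\end{proposition}

\begin{proposition}\label{PB}
Let $G$ be a family of size $1$ and $\om$ a weight. Then
\begin{align}
\|\BB_G(v,f)\|_q&\les\|\nabla v\|_q\|f\|_{S,\sigma},\label{B1}\\
\|\nabla\BB_G(v,f)\|_{q/2,0}+\|\BB_G(v,\pa_jf)\|_{q/2}&\les\|\nabla v\|_{q,0}\|f\|_q,\label{B2}\\
\|\nabla\BB_G(v,f)\|_{2,\om}+\|\BB_G(v,\pa_jf)\|_{2,\om}&\les\|\nabla v\|_{p,\om}\|f\|_q,\label{B3}\\
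\iint|\BB_G(v,f)||\phi|^2dxdt&\les\|\nabla v\|_{Y_\phi,-1/2}\|f\|_{Y_\phi,-1/2}.\label{B4}
\end{align}
\end{proposition}

We need two summation lemmas.

\begin{lemma}\label{Lsyn}
Suppose that $F_\la=\int_0^\infty P_\la a(\mu)\dm$ for all $\la$, and that $\|\nabla^ja(\mu)\|_{Y'}\le b\mu^j\|\dot P_\mu v\|_Y$ for $j=0$ and $j=k+2$. Then
\begin{equation}\label{syn}
\|\nabla F_\la\|_{Y'}\les b\sum_\mu\min\big(\la/\mu,(\mu/\la)^{k+1}\big)\|\nabla v_\mu\|_Y .
\end{equation}
Hence $\|\nabla F\|_{Y',\om}\les b\|\nabla v\|_{Y,\om}$ if $\om$ is a weight or $\om=\la^{-1/2}$.
\end{lemma}

\begin{proof}
Use $j=0$ for $\mu\ge\la$ and $j=k+2$ for $\mu<\la$, together with $\mu\|\dot P_\mu v\|_Y\les\sum_{\mu/2\le\mu'\le4\mu}\|\nabla v_{\mu'}\|_Y$. The last claim follows from Schur's test.
\end{proof}

For instance, let $H$ be smooth and $a(\mu)=\mu\pa_\mu H(P_{\le\mu}v)$. As $\mu\to0$ the gradient of $H(P_{\le\mu}v)$ is $O(\mu)$, so $P_\la H(P_{\le\mu}v)\to0$. Thus the lemma applies to $F=H(v)$, and
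\begin{equation}\label{moser}
\|\nabla H(v)\|_\om\le C(H,\|v\|_\infty)\|\nabla v\|_\om .
\end{equation}

\begin{lemma}\label{Lsum}
If $\sum_{\la>\La}x_\la^2\le\sum_\la\min(1,\la/\La)^{2k+1}y_\la^2$ for all dyadic $\La$, then $\|x_\la\|_{\ell^2_\om}\les\|y_\la\|_{\ell^2_\om}$ for every weight.
\end{lemma}

\begin{proof}
Multiply the hypothesis by $\om(2\La)^2-\om(\La)^2\ge0$ and sum over $\La$. Then add $\om(0+)^2$ times the inequality $\sum x_\la^2\le\sum y_\la^2$. The coefficient of $x_\la^2$ is $\om(\la)^2$. That of $y_\la^2$ is at most $\om(\la)^2+\sum_{\La\ge\la}\om(2\La)^2(\la/\La)^{2k+1}\les\om(\la)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pprod}]
a) We decompose
\[
P_\la(Gf)=P_\la(\tilde P_\la G\,P_{\le\eta\la}f)+\sum_{\mu>\eta\la}P_\la(Gf_\mu).
\]
Since $\|P_{\le\eta\la}f\|_\infty\les\eta\la\|f\|_{L^\infty L^n}$, the first term gives the last term of \eqref{prod}. For $\mu\ge16\la$ we may replace $G$ by $\tilde P_\mu G$. Then, by Cauchy--Schwarz and H\"older,
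\[
|P_\la(Gf_\mu)|\les(K_\la*|\tilde P_\mu G|^2)^{1/2}(K_\la*|f_\mu|^2)^{1/2}\les\frac\la\mu[G]\,(K_\la*|f_\mu|^2)^{1/2}.
\]
With \eqref{conv} we get $\|P_\la(Gf_\mu)\|_Y\les\min(1,\la/\mu)[G]\|f_\mu\|_Y$ for all $\mu$. Schur's test concludes the proof.

b) The product $P_{\le\La/8}f_1\,P_{\le\La/8}f_2$ is annihilated by $P_\la$ for $\la>\La$. By \eqref{LP},
\[
\sum_{\la>\La}\|P_\la(f_1f_2)\|_{p'}^2\les\|f_2\|_q^2\sum_{\la>\La/8}\|P_\la f_1\|_2^2+\|f_1\|_{q/2}^2\sum_{\la>\La/8}\|P_\la f_2\|_p^2 .
\]
Lemma \ref{Lsum} gives \eqref{lei2}. The proof of \eqref{lei1} differs only in the exponents.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PB}]
The bounds for $\nabla\BB_G$ follow from Lemma \ref{Lsyn} with $b=C\|f\|_q$. The functions $\mu\dot P_\mu v$ and $\mu^{-1}P_{\le\mu}\pa_jf$ are obtained from $\nabla v$ and $f$ by convolution with mean zero Schwartz kernels at scale $\mu^{-1}$. Hence their $L^2(\dm)$ norms $\Sigma_1$ and $\Sigma_2$ obey the square function estimates $\|\Sigma_1\|_q\les\|\nabla v\|_q$ and $\|\Sigma_2\|_q\les\|f\|_q$. As $|\BB_G(v,\pa_jf)|\les\Sigma_1\Sigma_2$, we have \eqref{B2}. For \eqref{B1} we use
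\[
|\BB_G(v,f)|\les\Sigma_1\Big(\int_0^\infty\mu^{-2}\|P_{\le\mu}f\|_\infty^2\dm\Big)^{1/2}\les\Sigma_1\|f\|_{S,\sigma}.
\]

Next, let $a(\mu)$ be the integrand of $\BB_G(v,\pa_jf)$ and $y(\mu)=\|\mu\dot P_\mu v\|_p$. Then $\|\nabla^{k+1}a(\mu)\|_2\les\mu^{k+1}y(\mu)\|f\|_q$, so
\[
\Big\|P_{>\La/2}\int_0^\La a(\mu)\dm\Big\|_2^2\les\|f\|_q^2\int_0^\La(\mu/\La)^{2k+1}y(\mu)^2\dm .
\]
By Cauchy--Schwarz in $\mu$, H\"older and Minkowski,
\[
\Big\|\int_\La^\infty a(\mu)\dm\Big\|_2^2\les\|\Sigma_2\|_q^2\int_\La^\infty y(\mu)^2\dm .
\]
Lemma \ref{Lsum} now gives \eqref{B3}. Finally, the left side of \eqref{B4} is bounded by a multiple of
\[
\int_0^\infty\Big(\mu^{-1/2}\sum_{\la\le4\mu}\|\nabla v_\la\|_{Y_\phi}\Big)\Big(\mu^{-1/2}\sum_{\la\le4\mu}\|f_\la\|_{Y_\phi}\Big)\dm,
\]
and we apply Cauchy--Schwarz and Schur's test.
\end{proof}

\section{Nonlinear estimates}\label{non}

Throughout this section $u$ is a smooth solution on $I$. Our objective is the following a priori bound.

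\begin{theorem}\label{T3}
For every $M>0$ there are $\e_0,C>0$, depending also on $k$, such that if $\e\le\e_0$ and
\begin{equation}\label{hyp}
\|u(0)\|_{\dot H^{n/2}}\le M,\qquad\|\nabla u\|_q\le\e^4,
\end{equation}
then $\|\nabla u\|_{S,\om}\le C\|\nabla u(0)\|_\om$ for every weight $\om$.
\end{theorem}

\subsection{The gauge}
Using local unitary frames and a partition of unity whose squares add up to $1$, we obtain an isometric, complex linear bundle embedding $\iota:TN\to N\times\C^m$. We extend $\iota(y)$ by zero to the normal space. Then $\iota J=i\iota$ and $\iota^*\iota=\pi$, where the star denotes the real adjoint. We equip $N\times\C^m=\iota TN\oplus(\iota TN)^\perp$ with the sum of the Levi-Civita connection and any unitary connection on the complement. Since $N$ is K\"ahler, this sum has the form $d+\Gamma$, where $\Gamma$ is a one-form with skew-Hermitian values. We extend $\iota$, $\Gamma$ and the other tensors on $N$ smoothly to $\R^{n'}$, keeping $\Gamma$ skew-Hermitian. Let $\Omega=d\Gamma+\Gamma\wedge\Gamma$.

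Let $U(\mu)=P_{\le\mu}u$. We construct unitary matrices $g(\mu)=g(\mu,t,x)$ with
\begin{equation}\label{ode}
\mu\pa_\mu g(\mu)+\gamma(\mu)g(\mu)=0,\qquad\gamma(\mu)=\Gamma(U(\mu))\dot P_\mu u .
\end{equation}
First we solve \eqref{ode} for $\mu\ge\mu_0$ with $g(\mu_0)=\mathrm{Id}$. As $u$ is bounded, $|\nabla^j\gamma(\mu)|\les\mu^j$. As $\gamma$ is skew-Hermitian, induction on $j\ge1$ gives $\pa_\mu|\nabla^jg(\mu)|\les\mu^{j-1}$. So $g(\mu)$ is a family of size $O(1)$. Moreover, every space-time derivative of $\gamma(\mu)$ of positive order is $O(\min(\mu,\mu^{-1}))$, with a constant depending on $u$. The same induction shows that every such derivative of $g(\mu)$ is $O(\min(\mu,1))$, uniformly in $\mu_0$. By Arzel\`a--Ascoli we may let $\mu_0\to0$ along a sequence. This gives a solution of \eqref{ode} on $(0,\infty)$ with the same bounds. As $\mu\to\infty$ it converges, uniformly with all derivatives, to a unitary matrix function which we call $g$.

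For $\alpha=0,\dots,n$ let
\[
A_\alpha=g^*\pa_\alpha g+g^*\big(\Gamma(u)\pa_\alpha u\big)g .
\]
The same expression formed with $U(\mu)$ and $g(\mu)$ tends to $0$ as $\mu\to0$. By \eqref{ode}, its derivative in $\mu$ is the curvature $g(\mu)^*\Omega(U)(\pa_\mu U,\pa_\alpha U)g(\mu)$. Therefore
\begin{equation}\label{A}
A_\alpha=\BB_W(u,\pa_\alpha u),\qquad W(\mu)=g(\mu)^*\Omega(U(\mu))g(\mu),
\end{equation}
and $W$ is a family of size $O(1)$.

We set $\EE=\iota(u)^*g$ and $\psi_l=\EE^*\pa_lu$. Then $\pa_lu=\EE\psi_l$ and $|\psi|=|\nabla u|$. Let $D_\alpha=\pi(u)\pa_\alpha$ be the covariant derivative along $u$. A tangent vector field $\zeta$ along $u$ satisfies $\EE^*D_\alpha\zeta=(\pa_\alpha+A_\alpha)\EE^*\zeta$. Hence
\begin{equation}\label{cov}
(L_A+B)\EE^*\zeta=i\EE^*(D_t-JD_jD_j)\zeta,\qquad B=iA_0-\pa_jA_j+A_jA_j,
\end{equation}
where $A=(A_1,\dots,A_n)$. Differentiating \eqref{SM} gives $(D_t-JD_jD_j)\pa_lu=J\,\mathrm{Rm}(\pa_lu,\pa_ju)\pa_ju$, with $\mathrm{Rm}$ the curvature tensor of $N$. Thus
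\begin{equation}\label{psi}
L_A\psi_l=\NN_l:=-B\psi_l-\EE^*\mathrm{Rm}(\pa_lu,\pa_ju)\pa_ju .
\end{equation}
We drop the index $l$ from now on.

We call \emph{coefficient} a function $G=H(u,g)$, where $H$ is a fixed smooth function. We call \emph{field} a finite sum of products $G\,\pa_jG'$, with $G$ and $G'$ coefficients. Thus $\EE$ is a coefficient, while $\nabla u$, $\psi$ and $A$ are fields. By \eqref{ode} there is a smooth $H_1$ such that
\begin{equation}\label{H1}
\mu\pa_\mu H(U(\mu),g(\mu))=H_1(U(\mu),g(\mu))\,\dot P_\mu u .
\end{equation}
So Lemma \ref{Lsyn} applies to $F=G$. If $\om$ is a weight or $\la^{-1/2}$, it gives
\begin{equation}\label{coef}
\|\nabla G\|_{Y,\om}\les\|\nabla u\|_{Y,\om},\qquad[G]\les1+M_1,\qquad\text{where }M_1=\|\nabla u\|_{L^\infty L^n}.
\end{equation}
We apply \eqref{prod} to $\psi=\EE^*\nabla u$. We also apply it to $\nabla u=\EE\psi$, with $\eta M_1$ so small that the last term can be absorbed. Provided that $\|\nabla u\|_{Y,\om}<\infty$, we obtain
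\begin{equation}\label{equiv}
C(M_1)^{-1}\|\psi\|_{Y,\om}\le\|\nabla u\|_{Y,\om}\le C(M_1)\|\psi\|_{Y,\om}.
\end{equation}
These arguments also apply at the single time $t=0$. Under \eqref{hyp} they give
\begin{equation}\label{data}
\|\psi(0)\|_\om\le C(M)\|\nabla u(0)\|_\om .
\end{equation}

\subsection{The a priori bound}

\begin{proof}[Proof of Theorem \ref{T3}]
The norm $\|\nabla u\|_{S,\sigma}$ depends continuously on the endpoints of the interval, and it is $O(M)$ on $\{0\}$. So we may assume that $\|\nabla u\|_{S,\sigma}\le R$, where $R$ is a large constant depending on $M$, provided that we prove the theorem with $C$ independent of $R$. The number $\e_0$ may depend on $R$.

\medskip
\noindent\textbf{Step 1: the perturbative terms.} By \eqref{Bern}, \eqref{coef} and \eqref{prod}, we have $M_1\les R$ and every field satisfies $\|f\|_{S,\om}\le C(R)\|\nabla u\|_{S,\om}$. The equation can be written as
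\begin{equation}\label{V}
\pa_tu=\dv V,\qquad V=J(u)\nabla u-\nabla\Delta^{-1}\big(\pa_j[J(u)]\,\pa_ju\big).
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, $\|V\|_q\les(1+M_1)\|\nabla u\|_q$. Now \eqref{A}, \eqref{B1}--\eqref{B3} and \eqref{lei1} give
\begin{align}
\|A\|_q+\|\nabla A\|_{q/2,0}+\|B\|_{q/2}&\le C(R)\e^4,\label{small}\\
\|\nabla A\|_{2,\om}+\|B\|_{2,\om}&\le C(R)\e^4\|\nabla u\|_{S,\om}.\label{small2}
\end{align}
By \eqref{LP}, $A$ is a potential if $\e$ is small. The products $\pa_ju\otimes\pa_lu$ obey the same bounds as $B$. So each term of $\NN$ is a field times a function with these bounds. From \eqref{lei2}, \eqref{loc} and Lemma \ref{Lcom} we obtain
\begin{equation}\label{src}
\big\|\,\|L_A\psi_\nu\|_{p'}\big\|_{\ell^2_\om}\le C(R)\e^4\|\nabla u\|_{S,\om}.
\end{equation}

\medskip
\noindent\textbf{Step 2: the smoothing constant.} By definition,
\[
\MM_A(\psi_\nu)\les\|\psi_\nu(0)\|_{L^2}+\e\|\psi_\nu\|_p+\e^{-1}\|L_A\psi_\nu\|_{p'} .
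\]
With \eqref{data} and \eqref{src} this gives $\|\MM_A(\psi_\nu)\|_{\ell^2_\sigma}\le C(M)+C(R)\e\le C(M)+1$. By \eqref{en} and Sobolev's inequality, $M_1=\|\psi\|_{L^\infty L^n}\le C(M)$. So the constants in \eqref{equiv} do not depend on $R$. Combining \eqref{equiv} and \eqref{b2}, we get
\begin{equation}\label{Yu}
\nu^{1/2}\|\nabla u\|_{Y_\phi,-1/2}\le C(M)\MM_{A'}(\phi)
\end{equation}
for every potential $A'$ and every wave $\phi$ of frequency $\nu$. Then \eqref{A} and \eqref{B4} yield
\begin{equation}\label{kA}
\kappa(|A|)\le C(M).
\end{equation}

\medskip
\noindent\textbf{Step 3: conclusion.} We can now apply Proposition \ref{Plin} to each $\psi_\nu$, with $f'=0$. By \eqref{equiv}, \eqref{data} and \eqref{src},
\[
\|\nabla u\|_{S,\om}+\|\MM_A(\psi_\nu)\|_{\ell^2_\om}\le C(M)\|\nabla u(0)\|_\om+C(R)\e^4\|\nabla u\|_{S,\om}.
\]
The last term is absorbed, and we arrive at
\begin{equation}\label{final}
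\|\nabla u\|_{S,\om}+\|\MM_A(\psi_\nu)\|_{\ell^2_\om}\le C(M)\|\nabla u(0)\|_\om .
\end{equation}
This proves the theorem.
\end{proof}

Since $R$ is determined by $M$, the estimates \eqref{small}--\eqref{final} all hold under \eqref{hyp}, with constants that depend on $M$ but not on $\e$.

\section{Estimates for differences}\label{dif}

In this section the implicit constants may depend on $M$ and $s$, but not on $\e$.

\subsection{Estimates in $L^2$}
Here only one of the two solutions has to be smooth.

\begin{proposition}\label{PL2}
For every $M$ there is $\eta_0>0$ with the following property. Let $\e\le\eta_0$, let $u$ be a smooth solution satisfying \eqref{hyp}, and let $v$ be a weak solution with $\|\nabla v\|_q\le\e^4$. Set $w=v-u$ and, for dyadic $\La$,
\[
\theta(\La)=\sup_\la\om_\La(\la)\big(\|\nabla u_\la\|_S+\|\nabla v_\la\|_S\big).
\]
If $\La^{n/2}\|w(0)\|_{L^2}+\theta(\La)\le\eta_0$, then
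\[
\|w\|_S\les\|w(0)\|_{L^2}+\La^{-n/2}\theta(\La).
\]
\end{proposition}

\begin{proof}
By \eqref{CL2}, $w\in C(I;L^2)$, and $w$ is bounded. We work with $\zeta=\pi(u)w$ and $z=\EE^*\zeta=\EE^*w$. Since $u$ and $v$ take values in $N$, we have $|w-\zeta|\les|w|^2$.

We first find an equation for $z$. We have
\[
D_\alpha\zeta=\pi(u)\pa_\alpha v-\pa_\alpha u+\beta\,\pa_\alpha u,\qquad\text{where}\quad\beta X=\pi(u)\big(d\pi(u)[\pi(u)X]\big)w .
\]
We use the equations for $u$ and $v$, and the identity $\Delta v=\pi(v)\Delta v+\pa_j[\pi(v)]\pa_jv$. The result is
\begin{align*}
(D_t-JD_jD_j)\zeta={}&\beta'\Delta v+\beta J(u)\Delta u-J(u)\pa_j(\beta\,\pa_ju)\\
&-J(u)\pa_j[\pi(v)]\pa_jv-J(u)\pa_j[\pi(u)]\pa_jv,
\end{align*}
where $\beta'=\pi(u)(J(v)-J(u))\pi(v)$. This is valid in the sense of distributions, since $\zeta$ is an affine function of $v$ with smooth coefficients.

Along $N$ we have $\pi(d\pi)\pi=0$. It follows that the last two terms are $O(|w|(|\nabla u|+|\nabla v|)^2)$. It also follows that $w$ can be replaced by $w-\zeta$ in $\beta$, so $\beta=O(|w|^2)$. The K\"ahler condition says that $\pi(dJ)\pi=0$, so $\beta'=O(|w|^2)$ as well. Both $\beta$ and $\beta'$ are smooth functions of $(u,v)\in N\times N$, hence their differentials are $O(|w|)$. We now apply \eqref{cov} and write the second order terms in divergence form. As $|\nabla\EE|\les|\nabla u|+|A|$, we obtain
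\[
L_Az=-Bz+\pa_jr_j+r_0,\qquad|r_j|\les|w|^2\varrho,\quad|r_0|\les|w|\varrho^2,
\]
where $\varrho=|\nabla u|+|\nabla v|+|A|$ satisfies $\|\varrho\|_q\les\e^4$. In particular each $z_\nu$ is a wave.

Let $X^2=\sum_{\nu\le\La}\|z_\nu\|_S^2$ and $y=\La^{n/2}\|w\|_S$. We apply Proposition \ref{Plin} to $z_\nu$, $\nu\le\La$. By \eqref{LP}, Lemma \ref{Lcom} and \eqref{small},
\[
X\les\|w(0)\|_{L^2}+\e^4\Big(\sum_{\nu\le\La}\|z_\nu\|_p^2\Big)^{1/2}+\e^4\|w\|_p\big(1+\La\|w\|_q\big).
\]
The sum on the right is finite by Bernstein's inequality, so it can be absorbed. Splitting $w$ at frequency $\La$ and using \eqref{Bern} gives $\La\|w\|_q\les y+\e^4$.

At high frequencies we do not use the equation. Since $\EE$ and $w$ are bounded,
\[
\|P_{>\La}z\|_S\les\|P_{>\La/8}w\|_S+\|P_{>\La/8}\EE\|_S\les\La^{-n/2}\theta(\La),
\]
where $\EE$ is estimated by \eqref{syn}. Finally, $|w|\les|z|+|w||P_{\le\La}w|+|P_{>\La}w|$ and $\|P_{\le\La}w\|_\infty\les y$. Altogether,
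\[
y\les\La^{n/2}\|w(0)\|_{L^2}+\theta(\La)+\e^4y+y^2 .
\]
This holds on every subinterval containing $0$, and $y$ depends continuously on its endpoints. For small $\eta_0$ the claim follows.
\end{proof}

\subsection{Estimates in $H^s$}

\begin{proposition}\label{PHs}
Let $\frac n2<s\le k$ and $M>0$. There is $\e>0$ with the following property. Let $u,\tilde u$ be smooth solutions on $I\subset[-1,1]$ with $\|\nabla u(0)\|_{H^{s-1}},\|\nabla\tilde u(0)\|_{H^{s-1}}\le M$ and $\|\nabla u\|_q,\|\nabla\tilde u\|_q\le\e^4$. Then $w=\tilde u-u$ satisfies $\|w\|_{L^\infty H^s}\le C\|w(0)\|_{H^s}$, with $C=C(M,s)$.
\end{proposition}

\begin{proof}
Let $\delta=\|w(0)\|_{H^s}$ and $\varpi=\max(1,\la)^{s-1}$. By Theorem \ref{T3}, $\|\nabla u\|_{S,\varpi}+\|\nabla\tilde u\|_{S,\varpi}\les1$. With \eqref{CL2} this gives $\|w\|_{L^\infty H^s}\les1+\delta$, so we may assume that $\delta$ is small. Also $\theta(\La)\to0$ as $\La\to\infty$, at a rate depending only on $M$ and $s$. We apply Proposition \ref{PL2} with the largest dyadic $\La$ such that $\La^{n/2}\delta\le\eta_0/2$ (or with $\La\to\infty$ if $\delta=0$). It gives $\|w\|_S\les\delta$. Fix $s'\in(\frac n2,s)$ and define
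\[
\DD=\|\nabla w\|_{S,\varpi},\qquad b=\|w\|_S+\|\nabla w\|_{S,\max(1,\la)^{s'-1}} .
\]
We have to bound $\DD$. By interpolation,
\begin{equation}\label{interp}
b\le\eta\DD+C_\eta\delta\qquad\text{for all }\eta>0 .
\end{equation}
We construct the gauges of $u$ and $\tilde u$ along the same sequence $\mu_0\to0$. For any quantity $f$ built from $u$ we write $\dd f=\tilde f-f$.

\medskip
\noindent\textbf{Step 1: coefficients and fields.} By Bernstein's inequality,
\[
|\nabla^j\dd\gamma(\mu)|\les\mu^j\big(\|\dot P_\mu w\|_\infty+\|P_{\le\mu}w\|_\infty\|\dot P_\mu u\|_\infty\big)\les b\mu^j\min(\mu^{n/2},\mu^{n/2-s'}).
\]
We integrate $\mu\pa_\mu\dd g+\gamma\,\dd g=-(\dd\gamma)\tilde g$ and argue by induction on $j$. This shows that $\dd g(\mu)$ is a family of size $O(b)$. The same is then true of $\dd[H(U(\mu),g(\mu))]$ for each smooth $H$. In particular it is true of $\dd W$. Taking differences in \eqref{H1} and using Lemma \ref{Lsyn}, we get for every coefficient
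\[
[\dd G]\les b,\qquad\|\nabla\dd G\|_{Y,\om}\les\|\nabla w\|_{Y,\om}+b\|\nabla\tilde u\|_{Y,\om}.
\]
By \eqref{prod}, every field therefore satisfies
\begin{equation}\label{df}
\|\dd f\|_{S,\sigma}\les b,\qquad\|\dd f\|_{S,\varpi}\les\DD+b .
\end{equation}
The same argument at the single time $t=0$ gives $\|\dd\psi(0)\|_\varpi\les\delta$. Next we apply \eqref{prod}, with small $\eta$, to the two terms of $\nabla w=\EE\,\dd\psi+(\dd\EE)\tilde\psi$. After absorbing $C\eta\|\nabla w\|_{Y,\om}$, we find
\begin{equation}\label{back}
\|\nabla w\|_{Y,\om}\les\|\dd\psi\|_{Y,\om}+b\big(\|\nabla u\|_{Y,\om}+\|\nabla\tilde u\|_{Y,\om}\big)
\end{equation}
for $(Y,\om)=(S,\varpi)$ and for $(Y,\om)=(Y_\phi,\la^{-1/2})$.

\medskip
\noindent\textbf{Step 2: the perturbative terms.} From \eqref{A},
\begin{equation}\label{dA}
\dd A_\alpha=\BB_{\dd W}(\tilde u,\pa_\alpha\tilde u)+\BB_W(w,\pa_\alpha\tilde u)+\BB_W(u,\pa_\alpha w).
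\end{equation}
From \eqref{V}, $\pa_tw=\dv\dd V$ with $\|\dd V\|_q\les b$. Hence \eqref{B1}--\eqref{B3}, \eqref{lei1} and \eqref{df} give
\[
\|\dd A\|_q+\|\nabla\dd A\|_{q/2}+\|\dd B\|_{q/2}\les b,\qquad\|\nabla\dd A\|_{2,\varpi}+\|\dd B\|_{2,\varpi}\les b+\e^4\DD .
\]
The functions $\dd(\pa_ju\otimes\pa_lu)$ obey the same bounds as $\dd B$. By \eqref{psi} and \eqref{loc},
\[
L_A\dd\psi_\nu=F_\nu-2\,\dd A_j\,\pa_j\tilde\psi_\nu,
\]
where
\[
F_\nu=P_\nu\dd\NN+2\CC_\nu(\dd A,\tilde\psi)+2\CC_\nu(A,\dd\psi)-2(\pa_j\dd A_j)\tilde\psi_\nu .
\]
By \eqref{lei2}, the norm $\|\dd(B\psi)\|_{p',\varpi}$ is bounded by a multiple of
\[
\|\dd B\|_{2,\varpi}\|\tilde\psi\|_q+\|\dd B\|_{q/2}\|\tilde\psi\|_{p,\varpi}+\|B\|_{2,\varpi}\|\dd\psi\|_q+\|B\|_{q/2}\|\dd\psi\|_{p,\varpi}\les b+\e^4\DD .
\]
The curvature term in $\NN$ has the same form as $B\psi$. By Lemma \ref{Lcom} and H\"older's inequality, the other terms of $F_\nu$ are bounded by the same four products with $\nabla A$ in place of $B$. So the sequence $\|F_\nu\|_{p'}$ has $\ell^2_\varpi$ norm $\les b+\e^4\DD$.

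\medskip
\noindent\textbf{Step 3: the magnetic term.} Let
\[
x_\nu=\|\dd\psi_\nu\|_S+\MM_A(\dd\psi_\nu),\qquad y_\nu=\MM_{\tilde A}(\tilde\psi_\nu),\qquad\kappa'=\kappa(|\dd A|).
\]
By \eqref{final}, $\|y_\nu\|_{\ell^2_\varpi}\les1$. In Proposition \ref{Plin} we can treat $\dd A_j\pa_j\tilde\psi_\nu$ in two ways. Its $L^{p'}$ norm is at most $\|\dd A\|_q\|\nabla\tilde\psi_\nu\|_2\les b\nu y_\nu$. Alternatively we take $a=|\dd A|$ and use \eqref{kap}. Thus
\begin{equation}\label{x}
x_\nu\les\|\dd\psi_\nu(0)\|_{L^2}+\|F_\nu\|_{p'}+\min(b\nu,\kappa')\,y_\nu .
\end{equation}
Since $\tilde u$ is smooth, $y_\nu$ decays rapidly as $\nu\to\infty$, and so $\|x_\nu\|_{\ell^2_\sigma}<\infty$. We estimate \eqref{dA} by \eqref{B4}, and then use \eqref{Yu}, \eqref{back}, and \eqref{b2} with $f=\dd\psi$. This gives the first inequality below. The second follows from \eqref{x}, for any $\La\ge1$:
\[
\kappa'\les\|x_\nu\|_{\ell^2_\sigma}+\e^{-1}b\les\delta+\e^4\DD+(\e^{-1}+\La)b+\La^{n/2-s}\kappa' .
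\]
We fix $\La=\La(M,s)$ so that the last term is absorbed. Returning to \eqref{x} and \eqref{back}, we get
\[
\DD\les\|x_\nu\|_{\ell^2_\varpi}+b\les\delta+\e^4\DD+\e^{-1}b .
\]
We fix $\e$ small and then use \eqref{interp}. The result is $\DD\le C\delta$.
\end{proof}

\section{Proofs of the main results}\label{main}

Let $\HH^\infty=\bigcap_s\HH^s$. We use the classical existence theorem of \cite{DW}, see also \cite{Mc}. It provides an integer $l_0$ such that a smooth $u_0$ which is constant outside a compact set has a smooth solution on $[-T,T]$, where $T>0$ depends only on an upper bound for $\|\nabla u_0\|_{H^{l_0}}$. Moreover, for $l\ge l_0$, $\|\nabla u\|_{L^\infty H^l}$ is bounded in terms of $\|\nabla u_0\|_{H^l}$.

By Arzel\`a--Ascoli the same holds for every $u_0\in\HH^\infty$. Indeed, $u_0$ is a local limit of such maps, with gradients bounded in each $H^l$. To see this, let $\Pi$ be the nearest point projection onto $N$, extended smoothly from a neighborhood of $N$. If $n\ge3$, then $u_0$ has a limit $Q$ at infinity and $u_0-Q\in L^{2n/(n-2)}$. We take $\Pi(Q+\varphi(x/j)(u_0-Q))$. If $n=2$, choose $r_j\to\infty$ such that $\|\nabla u_0\|^2_{H^j(||x|-r_j|<2)}\le(jr_j)^{-1}$. On the circle $|x|=r_j$ the map $u_0$ is then within $O(j^{-1/2})$ of a point $Q_j\in N$. Let $v_j(x)=u_0(\tau_j(|x|)x/|x|)$, where $\tau_j$ is $\min(r,r_j)$ smoothed at unit scale. We take $\Pi(Q_j+\varphi(x/2r_j)(v_j-Q_j))$.

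\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1: smooth data.} Given $M$, fix $\e$ so small that Theorem \ref{T3} and Proposition \ref{PL2} apply with $k=n$. Let $u$ be a smooth solution satisfying \eqref{hyp}. Then $\|u\|_{L^\infty\dot H^{n/2}}\le C(M)$. For any other $k$ we can split the interval into $O_{M,k}(1)$ pieces on which Theorem \ref{T3} applies with that $k$. Hence, for all $k$ and all weights,
\begin{equation}\label{all}
\|\nabla u\|_{S,\om}\le C(M,k)\|\nabla u_0\|_\om .
\end{equation}
In particular $\|\nabla u(t)\|_{H^{l_0}}$ stays bounded. So $u$ can be continued as long as \eqref{hyp} holds.

Now let $u_0\in\HH^\infty$ satisfy \eqref{tail}. Suppose that \eqref{hyp} holds on an interval contained in $I=[-c\La^{-2},c\La^{-2}]$. For $L\ge1$ we split $\nabla u$ at frequency $L\La$. Bernstein's inequality and \eqref{all} give
\[
\|\nabla u\|_q\les(cL^2)^{1/q}\|\nabla u\|_{S,\sigma}+\|\nabla u\|_{S,\om_{L\La}}\le C(M)\big((cL^2)^{1/q}+L^{-1}+c\big).
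\]
We choose $L$ and then $c=c(M,\e)$ so that this is at most $\e^4/2$. By continuity, $u$ exists and satisfies \eqref{hyp} and \eqref{all} on all of $I$.

\medskip
\noindent\textbf{Step 2: approximation of the data.} Take $k\ge\max(n,s)$. For every compact subset of $\HH^s$ there is a weight with
\begin{equation}\label{omega}
\om(\la)=1\ \text{ for }\la\le1,\qquad\la^{1-s}\om(\la)\to\infty\ \text{ as }\la\to\infty,
\end{equation}
such that $\|\nabla v\|_\om$ is bounded on that set. We fix such a weight for $\{u_0\}$. As in \cite{SU}, we compare $P_{\le j}u_0(x)$ with the values of $u_0$ on the ball of radius $1/j$ about $x$. This gives
\[
\sup_x\operatorname{dist}(P_{\le j}u_0(x),N)\les j^{-1}\|\nabla P_{\le j}u_0\|_{L^\infty}+j^{n/2}\|P_{>j}u_0\|_{L^2}\to0 .
\]
So $u_0^j=\Pi(P_{\le j}u_0)$ belongs to $\HH^\infty$ for large $j$, and $u_0^j-u_0\to0$ in $L^2$. By \eqref{moser}, $\|\nabla u_0^j\|_{\om'}\les\|\nabla u_0\|_{\om'}$ for every weight $\om'$. In view of \eqref{omega}, $\|u_0^j-u_0\|_{H^s}\to0$.

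\medskip
\noindent\textbf{Step 3: existence.} Suppose that $u_0$ satisfies \eqref{tail} with the constants $M/2$ and $c/2$. Every $u_0\in\HH^s$ does so for suitable $M$ and $\La$. For large $j$, Step 1 gives smooth solutions $u^j$ on $I$ with data $u_0^j$, and $\|\nabla u^j\|_{S,\om}$ is bounded. Thus for any pair of them $\theta(\La')\to0$ as $\La'\to\infty$, uniformly. By Proposition \ref{PL2}, $\|u^j-u^{j'}\|_S\to0$ as $j,j'\to\infty$. Together with \eqref{omega} this gives a limit $u$ with
\[
\|u^j-u\|_S+\|\nabla(u^j-u)\|_{S,\max(1,\la)^{s-1}}\to0 .
\]
So $u\in C(I;\HH^s)$ is a strong solution with constant energy, and it satisfies \eqref{all}. After renaming the constants, this gives the life-span in b).

\medskip
\noindent\textbf{Step 4: uniqueness.} Let $v$ be any strong solution with data $u_0$. By interpolation and Sobolev's inequality, $\nabla v\in L^q$ on compact intervals. So $\|\nabla v\|_q\le\e^4$ on a small interval about $0$. The sequence $\la^\sigma\|\nabla v_\la\|_S$ is bounded. It tends to $0$ as $\la\to\infty$, because $|\nabla|^{n/2}v\in C_tL^2\cap L^p$. We apply Proposition \ref{PL2} to $u^j$ and $v$, and let first $j$ and then the frequency parameter tend to infinity. This gives $v=u$ near $t=0$. Hence the set of times at which two strong solutions agree is open and closed.

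We can now define the maximal solution. On a compact part of its life-span the values $u(t)$ form a compact subset of $\HH^{n/2}$. So Step 3 applies at all these times with the same $M$ and $\La$. In finitely many steps we see that $u$ is continuous in $\HH^s$, and that it is smooth if $u_0\in\HH^\infty$. This proves a) and b).

\medskip
\noindent\textbf{Step 5: dependence on the data.} Now let $u_0^j\to u_0$ be any convergent sequence in $\HH^s$. By the last paragraph it suffices to prove c) on the interval $I$ of Step 3, assuming that the hypotheses of that step hold for $u_0$ with strict inequalities. Then for large $j$ the solutions $u^j$ exist on $I$. Moreover, $\|\nabla u^j\|_{S,\om}$ is bounded for a weight as in \eqref{omega}.

For each $\la$ the functions $\pa_tP_{\le\la}u^j$ are bounded in $L^\infty L^2$. So every subsequence of $u^j$ has a further subsequence which converges in $C(I;H^1_{loc})$. The limit $v$ is a weak solution with data $u_0$ and $\|\nabla v\|_{S,\om}<\infty$. By \eqref{CL2} and \eqref{omega} it is a strong solution, so $v=u$. The energies are constant in time and converge, and the set $\{\nabla u(t):t\in I\}$ is compact in $L^2$. Therefore the local convergence improves to $\nabla u^j\to\nabla u$ in $C(I;L^2)$. By \eqref{omega} and \eqref{Bern} we conclude that
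\begin{equation}\label{cv}
\nabla u^j\to\nabla u\quad\text{in }C(I;H^{s-1})\cap L^q(I\times\R^n).
\end{equation}
This proves c).

For d) we run Steps 1--3 with $\e$ also as small as Proposition \ref{PHs} requires. Since $s>\frac n2$, \eqref{tail} holds with $\La$ depending only on $M$ and $s$. We apply Proposition \ref{PHs} to the smooth approximations of $u$ and $\tilde u$, and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that both alternatives fail. Then there are $M$ and $t_0<T_+$ such that $\|u(t_0)\|_{\dot H^{n/2}}<M$ and $\|\nabla u\|_{L^q([t_0,T_+)\times\R^n)}<\e_0^4$, with $\e_0$ given by Theorem \ref{T3} for this $M$ and $k=n$. We approximate $u(t_0)$ as in Step 2, with $s=\frac n2$ and the corresponding weight $\om$. Let $t_0<t_1<T_+$. By c) and \eqref{cv}, for large $j$ the smooth solutions exist on $[t_0,t_1]$ and satisfy \eqref{hyp} there. Theorem \ref{T3} gives $\|\nabla u(t_1)\|_\om\le C(M)\|\nabla u(t_0)\|_\om$. By \eqref{omega}, $u(t_1)$ then satisfies \eqref{tail} with constants and a frequency $\La$ independent of $t_1$. By b) the solution extends past $T_+$, a contradiction. For $n=2$ the second alternative is excluded by the conservation of energy.
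\end{proof}

\begin{proof}[Proof of Proposition \ref{P0}]
Let $f\ne0$ be a small real smooth function supported in the unit ball. Let $\eta_j(x)=j^{-1}\sum_{l=1}^j\varphi(2^{-l}x)$. Then $0\le\eta_j\le1$, and $\eta_j=1$ on the unit ball. By almost orthogonality, $\|\eta_j\|_{\dot H^a}=O(j^{-1/2})$ for every $a\ge\frac n2$. Consider the data
\[
v^j_\pm(0)=(e^{if}\cos\eta_j,\ \pm\sin\eta_j)\in\Sp^2\subset\C\times\R .
\]
They equal $e_1$ outside a compact set. By \eqref{moser}, for large $j$ they are as small as we wish in $\dot H^{n/2}$, and they are bounded in every $\dot H^a$, $a\ge\frac n2$. Their difference $(0,2\sin\eta_j)$ tends to $0$ in $\dot H^{n/2}$. The solutions $v^j_\pm$ are global, and by \eqref{all} each of their space-time derivatives is bounded uniformly in $j$.

At $t=0$ and on the unit ball, the $\C$ component of $\pa_t(v^j_+-v^j_-)$ is $i(\sin2)\Delta e^{if}$. This function is not constant and does not depend on $j$. By Taylor's formula there are $t_*,c_*>0$ such that $\|\nabla(v^j_+-v^j_-)(t_*)\|_{L^n}\ge c_*$ for all large $j$. So the difference at time $t_*$ is bounded below in $\dot H^{n/2}$. The solutions $v^j_\pm(\la_j^2t,\la_jx)$ give the result, if $\la_j\to\infty$ so fast that their data differ from $e_1$ by $o(1)$ in $L^2$.
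\end{proof}

\begin{thebibliography}{CKSTT}

\bibitem[Be1]{Be1} Bejenaru, I., \emph{On Schr\"odinger maps}, Amer. J. Math. 130 (2008), 1033--1065.

\bibitem[Be2]{Be2} Bejenaru, I., \emph{Global results for Schr\"odinger maps in dimensions $n\ge3$}, Comm. Partial Differential Equations 33 (2008), 451--477.

\bibitem[Be3]{Be3} Bejenaru, I., \emph{A new resolution space for nonlinear Schr\"odinger equations and applications}, arXiv:2606.13927.

\bibitem[BIK]{BIK} Bejenaru, I., Ionescu, A.D. and Kenig, C.E., \emph{Global existence and uniqueness of Schr\"odinger maps in dimensions $d\ge4$}, Adv. Math. 215 (2007), 263--291.

\bibitem[BIKT]{BIKT} Bejenaru, I., Ionescu, A.D., Kenig, C.E. and Tataru, D., \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011), 1443--1506.

\bibitem[ChKi]{CK} Christ, M. and Kiselev, A., \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

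\bibitem[ChHa]{CH} Chung, P.-H. and Han, D., \emph{Large-data global criteria for two-dimensional critical-energy Schr\"odinger maps}, arXiv:2610.02721.

\bibitem[CKSTT]{CKSTT} Colliander, J., Keel, M., Staffilani, G., Takaoka, H. and Tao, T., \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem[DaGe]{DG} D'Ancona, P. and Georgiev, V., \emph{On the continuity of the solution operator to the wave map system}, Comm. Pure Appl. Math. 57 (2004), 357--383.

\bibitem[DiWa]{DW} Ding, W. and Wang, Y., \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001), 1446--1464.

\bibitem[DoSm]{DS} Dodson, B. and Smith, P., \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. Amer. Math. Soc. 367 (2015), 7193--7220.

\bibitem[IfTa]{IT} Ifrim, M. and Tataru, D., \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.

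\bibitem[IoKe1]{IK1} Ionescu, A.D. and Kenig, C.E., \emph{Low-regularity Schr\"odinger maps}, Differential Integral Equations 19 (2006), 1271--1300.

\bibitem[IoKe2]{IK2} Ionescu, A.D. and Kenig, C.E., \emph{Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\ge3$}, Comm. Math. Phys. 271 (2007), 523--559.

\bibitem[Ka]{Ka} Kato, J., \emph{Existence and uniqueness of the solution to the modified Schr\"odinger map}, Math. Res. Lett. 12 (2005), 171--186.

\bibitem[KaKo]{KK} Kato, J. and Koch, H., \emph{Uniqueness of the modified Schr\"odinger map in $H^{3/4+\e}(\R^2)$}, Comm. Partial Differential Equations 32 (2007), 415--429.

\bibitem[KeNa]{KN} Kenig, C.E. and Nahmod, A., \emph{The Cauchy problem for the hyperbolic-elliptic Ishimori system and Schr\"odinger maps}, Nonlinearity 18 (2005), 1987--2009.

\bibitem[Li1]{Li1} Li, Z., \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: energy critical case}, J. Eur. Math. Soc. 25 (2023).

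\bibitem[Li2]{Li2} Li, Z., \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: high dimensions}, J. Funct. Anal. 281 (2021).

\bibitem[Mc]{Mc} McGahagan, H., \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations 32 (2007), 375--400.

\bibitem[MRR]{MRR} Merle, F., Rapha\"el, P. and Rodnianski, I., \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013), 249--365.

\bibitem[Pe]{Pe} Perelman, G., \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem[PlVe]{PV} Planchon, F. and Vega, L., \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem[RoSc]{RS} Rodnianski, I. and Schlag, W., \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004), 451--513.

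\bibitem[ScUh]{SU} Schoen, R. and Uhlenbeck, K., \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983), 253--268.

\bibitem[Sh]{Sh} Shimizu, I., \emph{On uniqueness for Schr\"odinger maps with low regularity large data}, Differential Integral Equations 33 (2020), 207--222.

\bibitem[Sm1]{Sm1} Smith, P., \emph{Conditional global regularity of Schr\"odinger maps: subthreshold dispersed energy}, Anal. PDE 6 (2013), 601--686.

\bibitem[Sm2]{Sm2} Smith, P., \emph{Global regularity of critical Schr\"odinger maps: subthreshold dispersed energy}, arXiv:1112.0251.

\bibitem[Tao1]{Tao1} Tao, T., \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.

\bibitem[Tao2]{Tao2} Tao, T., \emph{Geometric renormalization of large energy wave maps}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (2004), Exp. No. XI.

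\bibitem[Ta]{Ta} Tataru, D., \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005), 293--377.

\bibitem[TuZh]{TZ} Tu, L. and Zhou, Y., \emph{Low-regularity Schr\"odinger map flow on high-dimensional periodic domains}, arXiv:2606.12926.

\end{thebibliography}
\end{document}
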